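\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}

\title[TQFTs detect all exotic spheres but Milnor's]{TQFTs detect all exotic spheres but the multiples of Milnor's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which homotopy spheres of dimension at least 5 are detected by topological quantum field theories (TQFTs). Gripaios and Randal-Williams showed that the boundaries of parallelisable $4k$-manifolds are not. We show that all others are, including the exotic Kervaire spheres. Over $\bC$ a single unitary theory suffices in each dimension, and the answer is the same for every ground field and for every tangential structure. An appendix constructs a reflection-positive invariant of $(4k+1)$-manifolds from Brown's Gauss sums.
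\end{abstract}

\maketitle

Which exotic spheres can be recognised by a topological quantum field theory (TQFT), that is, by a symmetric monoidal functor from a bordism category to vector spaces? Homotopy spheres differ from one another only in their smooth structures, so they give the cleanest test of how much smooth topology such a functor retains.

The known results point in both directions. Reutter \cite{Reu} proved that semisimple oriented TQFTs are blind to exotic structures in dimension 4. Reutter and Schommer-Pries \cite{RSP} used finite path integrals, with values in super vector spaces, to detect the spheres of dimensions $8k+1$ and $8k+2$ which are not spin boundaries, and asked whether all exotic spheres of dimension $>4$ can be detected \cite[Question 1.3]{RSP}. Gripaios and Randal-Williams showed that they cannot. Let $\Theta_d$ be the group of oriented homotopy $d$-spheres, let $\bP_{d+1}$ be the subgroup of those bounding parallelisable manifolds, and put
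$$R_d := \begin{cases} \bP_{d+1} & d \equiv 3 \bmod 4,\\ 0 & \text{otherwise.}\end{cases}$$
Thus $R_{4k-1}$ consists of the multiples of the Milnor sphere. By \cite[Theorem 1]{GRW}, every oriented TQFT $F$ over every field satisfies
\begin{equation}\label{eq:GRW}
F(M \# \Sigma) = F(M) \quad \text{for all } \Sigma \in R_d \text{ and all nonempty bordisms } M.
\end{equation}
Novey \cite{Nov} has since found further manifolds, though no further spheres, which a large class of TQFTs fails to distinguish. The parallel detection problem for framed configuration spaces was solved in \cite{KKM} for $d \not\equiv 1 \bmod 4$.

We complete the answer for $d \geq 5$ by proving that \eqref{eq:GRW} characterises $R_d$. The theories we construct: (i) detect every homotopy sphere which does not bound a parallelisable manifold; (ii) detect the Kervaire sphere whenever it is exotic, although it does bound one; (iii) are unitary, hence semisimple, and need no super vector spaces; (iv) have analogues over every field; (v) have analogues for every tangential structure. We make no claim about dimension 4, nor about extending these theories to higher codimension. Throughout, $d \geq 5$.

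The statement is simplest over $\bC$. A TQFT is \emph{unitary} if its state spaces are Hilbert spaces and reversing a bordism gives the adjoint map.

\begin{theorem}\label{thm:main}
For every character $\chi$ of $\Theta_d/R_d$ there is a unitary oriented TQFT $F_\chi : \cat{Bord}^{SO}_d \to \cat{Vect}_\bC$ with $F_\chi(S^d)>0$ and
$$F_\chi(M \# \Sigma) = \chi(\Sigma) \cdot F_\chi(M)$$
for all $\Sigma \in \Theta_d$ and all nonempty bordisms $M$. Furthermore, there is a single unitary oriented TQFT $F$ such that
$$F(\Sigma) = F(\Sigma') \iff \Sigma - \Sigma' \in R_d.$$
\end{theorem}

By \eqref{eq:GRW} no other characters occur, and no TQFT separates more spheres than $F$. When $d \not\equiv 3 \bmod 4$ the number $F(\Sigma)$ is a complete invariant of oriented homotopy spheres, so in these dimensions the question of Reutter and Schommer-Pries has a positive answer. For example, $F$ detects the exotic 8-sphere and takes eight different values on $\Theta_9$.

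The proof starts from an invariant of manifolds with a structure that is close to a stable framing, but has only a finite amount of freedom. We sum over these structures as in \cite{RSP}, and then recover a TQFT from its partition function using Doplicher--Roberts duality, as McNamara and Wang do in much greater generality in \cite{MW}. We first fix some language.

Given a fibration $B \to B\SO$, a \emph{$B$-manifold} is a compact manifold in a large Euclidean space with a lift of its normal Gauss map to $B$. The bordism groups are $\Omega^B_* = \pi_*(MB)$. The mirror image $\ol{M}$ under an ambient reflection inherits a $B$-structure, and reflection gives a contravariant involution $\dagger$ of $\cat{Bord}^B_d$. If $M$ and $M'$ have the same boundary $N$, placing them in a half-space defines a closed $B$-manifold $M \cup_N \ol{M'}$. We have $M \cup_N \ol{M} = \partial(M \times I)$ and the usual bordism relation
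\begin{equation}\label{eq:cocycle}
[M \cup_N \ol{M'}] + [M' \cup_N \ol{M''}] = [M \cup_N \ol{M''}].
\end{equation}
If $z$ is an invariant of closed $d$-dimensional $B$-manifolds, its \emph{gluing matrix} at $N$ is $\big(z(M \cup_N \ol{M'})\big)_{M,M'}$. We call a complex-valued $z$ \emph{positive} if it is multiplicative under disjoint union, $z(\emptyset)=1$, and all its gluing matrices are Hermitian, positive semidefinite and of finite rank.

A space $X$ is \emph{$\pi$-finite} if it has finitely many components, each with finite homotopy groups almost all of which vanish. For a function $\phi$ on $\pi_0 X$ we then put
$$\int_X \phi := \sum_{x \in \pi_0 X} \phi(x) \prod_{i \geq 1} |\pi_i(X,x)|^{(-1)^i}.$$
The weights are positive, and Fubini's theorem holds for fibrations of $\pi$-finite spaces \cite[Section 2.1]{RSP}.

We use two lemmas, whose proofs follow that of the theorem.

\begin{lemma}\label{lem:B}
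There are fibrations $B_r \to B\SO$ for $r \geq 1$, and compatible maps $B_{r'} \to B_r$ over $B\SO$ for $r \mid r'$, with the following properties.
\begin{enumerate}[(a)]
\item $B_r$ is simply connected, the fibre $\Phi_r$ is connected and $\pi$-finite, and $\pi_d(\SO) \to \pi_d(\Phi_r)$ is onto.
\item If $r$ is even then $w_1, \ldots, w_{d+1}$ vanish on $B_r$.
\item There is an $r_0$ such that $\pi_d^s \to \Omega_d^{B_r}$ is injective whenever $r_0 \mid r$.
\item If $r_0 \mid r$ and $m \geq 1$, then for some multiple $r'$ of $r$ the image of $\Omega^{B_{r'}}_{d+1} \to \Omega^{B_r}_{d+1}$ lies in $\operatorname{im}(\pi^s_{d+1}) + m \cdot \Omega^{B_r}_{d+1}$.
\end{enumerate}
\end{lemma}

By (a), $B_r$ has finite type and the rational homology of $B\SO$. So $\Omega_j^{B_r}$ is finitely generated, and is finite unless $4 \mid j$.

Now let $z$ be a positive invariant of $B$-manifolds, with values in a subfield $L \subseteq \bC$ closed under conjugation. Call an $L$-linear combination $f$ of bordisms $P \leadsto Q$ \emph{null} if $z(\tr(g f))=0$ for all $g : Q \leadsto P$. The null morphisms form a tensor ideal, preserved by the antilinear extension of $\dagger$. Let $\cat{C}(z,L)$ be obtained from the $L$-linearisation of $\cat{Bord}^B_d$ by dividing by this ideal and adjoining direct sums and summands.

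\begin{lemma}\label{lem:DR}
The rigid symmetric monoidal category $\cat{C}(z,L)$ is semisimple, has finite-dimensional morphism spaces, and has $\End(\emptyset)=L$. There is a faithful, $\dagger$-preserving, symmetric monoidal functor from $\cat{C}(z,\bC)$ to super Hilbert spaces, under which each simple object is purely even or purely odd. If $B = B\SO$ then all objects are even, so $z$ is the partition function of a unitary TQFT.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first find a structure $B = B_r$, a constant $\lambda>0$, and a positive invariant $z$ of $B$-manifolds with values in a cyclotomic field, such that
\begin{equation}\label{eq:zsphere}
z(\Sigma,s) = \lambda \cdot \chi(\Sigma)
\end{equation}
for every $\Sigma \in \Theta_d$ and every $B$-structure $s$ refining its orientation. Homotopy spheres are stably parallelisable \cite[Theorem 3.1]{KM}, so by Lemma \ref{lem:B} (a) every such $s$ comes from a stable framing.

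\emph{Case I: $\chi$ is trivial on $\bP_{d+1}$.} Take $r=r_0$. As $\Theta_d/\bP_{d+1}$ embeds in $\pi_d^s/\operatorname{Im} J$ \cite[Section 4]{KM}, we may extend $\chi$ to that group and pull it back to $\pi_d^s$. By Lemma \ref{lem:B} (c) it extends further to a character $\omega$ of $\Omega_d^B$ with values in the roots of unity, and hence with finite image. Put $z(M) = \omega([M])$. This satisfies \eqref{eq:zsphere} with $\lambda=1$. It is positive, since for any fixed $M_0$ bounding $N$ the relation \eqref{eq:cocycle} gives
$$z(M \cup_N \ol{M'}) = z(M \cup_N \ol{M_0}) \cdot \ol{z(M' \cup_N \ol{M_0})}.$$

\emph{Case II: $\chi$ is non-trivial on $\bP_{d+1}$.} By \cite{KM} and the definition of $R_d$, we have $d = 2n-1$ with $n$ odd, and $\bP_{2n} = \bZ/2$ is generated by the Kervaire sphere. The invariant $z$, with $\lambda = \sqrt{2}$, is constructed in Theorem \ref{thm:Kervaire} of the Appendix.

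For a compact oriented manifold $M$ let $\Str(M)$ be its space of $B$-structures, which is $\pi$-finite because $\Phi_r$ is. For $t \in \Str(\partial M)$ let $\Str(M,t)$ be the space of extensions of $t$. Define an invariant of closed oriented $d$-manifolds by
$$Z(M) := \int_{s \in \Str(M)} z(M,s).$$
It is multiplicative, and Fubini's theorem gives
\begin{equation}\label{eq:Fubini}
Z(M \cup_N \ol{M'}) = \int_{t \in \Str(N)} \int_{s \in \Str(M,t)} \int_{s' \in \Str(M',t)} z\big((M,s) \cup \ol{(M',s')}\big).
\end{equation}
For each of the finitely many components of $\Str(N)$, the two inner integrals form a positive semidefinite matrix of finite rank. So $Z$ is positive, and by Lemma \ref{lem:DR} it is the partition function of a unitary TQFT $F_\chi$.

For a homotopy sphere, $\Str(\Sigma) \simeq \map(S^d, \Phi_r)$ does not depend on $\Sigma$. Thus \eqref{eq:zsphere} gives $Z(S^d)>0$ and $Z(\Sigma) = \chi(\Sigma) Z(S^d)$. Regard $D^d \# \Sigma$ as a bordism $\emptyset \leadsto S^{d-1}$. Its pairing with $D^d \# \Sigma'$ is $Z(\Sigma \# \ol{\Sigma'}) = \chi(\Sigma)\ol{\chi(\Sigma')} Z(S^d)$. Hence
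\begin{equation}\label{eq:null}
(D^d \# \Sigma) - \chi(\Sigma) \cdot D^d
\end{equation}
has length zero, and so is null. Composing with the complement of a disc in $M$ gives $F_\chi(M \# \Sigma) = \chi(\Sigma) F_\chi(M)$.

Finally, unitary TQFTs have direct sums, under which their values on closed connected manifolds add \cite{Saw}. Let $F$ be the sum of $m_\chi$ copies of each $F_\chi$. If $\Sigma - \Sigma' \notin R_d$ then
$$F(\Sigma) - F(\Sigma') = \sum_\chi m_\chi F_\chi(S^d) \big(\chi(\Sigma) - \chi(\Sigma')\big)$$
is a non-zero linear form in the $m_\chi$. Choose positive integers $m_\chi$ at which none of these finitely many forms vanishes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:B}]
The Postnikov truncation $\tau_{\leq d+1} B\SO$ is the infinite loop space of a truncated spectrum $E$ of finite type. The cofibre of $\bS \to H\bZ$ has finite homotopy groups, so a non-zero multiple of any element of $\pi_{4i}(E)$ extends to a map $\Sigma^{4i} H\bZ \to E$. We obtain a map
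$$\varphi : A := \prod_{4 \leq 4i \leq d+1} K(\bZ,4i) \lra \tau_{\leq d+1} B\SO$$
which on homotopy groups is injective with finite cokernel. Let $B_r$ be the homotopy pullback of $B\SO \to \tau_{\leq d+1} B\SO$ along the composition of $\varphi$ with multiplication by $r$ on $A$. Multiplication by $r'/r$ induces the map $B_{r'} \to B_r$. The map $B_r \to A$ has $(d+1)$-connected fibre, and $\pi_j(\Phi_r)$ is the cokernel of $r\varphi_*$ on $\pi_{j+1}$. This gives (a).

For a prime $p$, the algebra $H^*(A;\bF_p)$ is generated by Steenrod operations applied to the fundamental classes, so multiplication by $p$ induces zero on its positive-degree part. Therefore
\begin{equation}\label{eq:zero}
\widetilde{H}_j(B_{pr};\bF_p) \lra \widetilde{H}_j(B_r;\bF_p) \quad \text{is zero for } j \leq d+1.
\end{equation}
Taking $p=2$ gives (b).

Call a system of abelian groups indexed by $r$ \emph{pro-zero} if for each $r$ the map from the term of some multiple $r'$ is zero. This property passes to subsystems, quotients and extensions. Let $C_r$ be the cofibre of the unit $\bS \to MB_r$. By the Thom isomorphism, \eqref{eq:zero} and induction on $|G|$, the system $H_j(C_r;G)$ is pro-zero for every finite abelian group $G$ and every $j \leq d+1$. The Moore spectrum $\bS/m$ has finite homotopy groups, so the Atiyah--Hirzebruch spectral sequence shows that $\pi_{d+1}(C_r \wedge \bS/m)$ is pro-zero. This group contains $\pi_{d+1}(C_r)/m$. So for all $r$ and $m$ there is a multiple $r'$ of $r$ with
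\begin{equation}\label{eq:divisible}
\operatorname{im}\big(\pi_{d+1}(C_{r'}) \to \pi_{d+1}(C_r)\big) \subseteq m \cdot \pi_{d+1}(C_r).
\end{equation}
Now consider the exact sequence
$$\pi^s_{d+1} \lra \Omega^{B_r}_{d+1} \lra \pi_{d+1}(C_r) \overset{\partial}\lra \pi_d^s \lra \Omega_d^{B_r}.$$
The map $\partial$ factors through $\pi_{d+1}(C_1)$. Applying \eqref{eq:divisible} with $r=1$ and $m = |\pi_d^s|$ gives an $r_0$ such that $\partial = 0$ whenever $r_0 \mid r$, which is (c). For such $r$ we have $\pi_{d+1}(C_r) = \Omega^{B_r}_{d+1}/\operatorname{im}(\pi^s_{d+1})$, and then \eqref{eq:divisible} is (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:DR}]
Duality identifies a morphism $f : P \to Q$ with $\hat{f} = (f \otimes \mathrm{Id}) \circ \mathrm{coev} : \emptyset \to Q \otimes P^\vee$. It identifies the null morphisms with the radical of the positive semidefinite form $z(w^\dagger v)$, which has finite rank. So the morphism spaces of the quotient are finite-dimensional, and $\End(\emptyset)=L$ by multiplicativity. If $\sum f_i^\dagger f_i = 0$ in the quotient then $\sum \hat{f}_i^\dagger \hat{f}_i=0$, so each $f_i=0$. After adjoining direct sums, each endomorphism algebra thus has an involution for which $f^\dagger f = 0$ implies $f=0$. Such an algebra has no nilpotent ideals, so is semisimple.

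When $L=\bC$ these algebras are $C^*$-algebras, and we may take the adjoined summands to be the images of self-adjoint idempotents. The Doplicher--Roberts theorem says that a rigid symmetric monoidal $C^*$-category with direct sums, subobjects and $\End(\mathbf{1})=\bC$ is equivalent to the category of finite-dimensional unitary representations of a compact group, with parity given by a central element of order at most two (\cite{DR}; see also \cite[Appendix B]{Mug}). This provides the functor.

For oriented bordisms $M, M' : N \leadsto N$, the trace $\tr(M'^\dagger M)$ is the union of $M$ and $\ol{M'}$ along their whole boundary. So if $B=B\SO$, the image of a non-zero self-adjoint idempotent $\epsilon$ of $N$ has superdimension $z(\tr \epsilon) = z(\tr \epsilon^\dagger \epsilon) > 0$. Every simple object is such an image, so is even.
\end{proof}

It remains to treat (iv) and (v).

\section*{Other ground fields}

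Equation \eqref{eq:GRW} holds over any field, and so does its converse.

\begin{theorem}\label{thm:fields}
Let $\Bbbk$ be a field and $\Sigma \in \Theta_d$. Then $F(M \# \Sigma) = F(M)$ for all TQFTs $F : \cat{Bord}_d^{SO} \to \cat{Vect}_\Bbbk$ and all nonempty bordisms $M$ if and only if $\Sigma \in R_d$.

If $\Bbbk$ has positive characteristic, then moreover every function $\Theta_d/R_d \to \Bbbk$ has the form $\Sigma \mapsto F(\Sigma)$ for such a TQFT.
\end{theorem}

In view of \eqref{eq:GRW}, only the existence of detecting theories needs proof. We keep the notation $B$, $z$, $Z$ from the proof of Theorem \ref{thm:main}.

\subsection*{Positive characteristic}

Let $\Bbbk$ have characteristic $p$. We cannot simply reduce $F_\chi$ modulo $p$: its integrals have denominators, and characters of $p$-power order become trivial. Instead we show that in this setting it is very easy to be a partition function.

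\begin{lemma}\label{lem:charp}
Let $f$ be a $\Bbbk$-valued invariant of closed connected oriented $d$-manifolds. Suppose that for each connected $N$ the matrix $f(M \cup_N \ol{M'})$, indexed by connected $M$ and $M'$, has finite rank. Then there is an oriented TQFT $F$ over $\Bbbk$ with
$$F(M) = |H^1(M;\bF_p)| \cdot f(M)$$
for all closed connected $M$.
\end{lemma}

\begin{proof}
We take coefficients in $\bF_p$. Let $T(N)$ be the $\Bbbk$-vector space with basis the finite set $H^1(N) \times H_0(N)$. For $M : P \leadsto Q$, let the matrix entry of $T(M)$ from $(a,u)$ to $(b,v)$ be
$$\#\{x \in H^1(M) : x|_P = a, \ x|_Q = b\}$$
if $u$ and $v$ have the same image in $H_0(M)$, and zero otherwise. This respects identities, disjoint unions and the symmetry. For a composition $M \cup_N M'$, the Mayer--Vietoris sequence shows that
$$H^1(M \cup_N M') \lra H^1(M) \times_{H^1(N)} H^1(M')$$
is onto, with kernel dual to $J := \ker(H_0(N) \to H_0(M) \oplus H_0(M'))$. It also shows that the number of elements of $H_0(N)$ with prescribed images $u \in H_0(M)$ and $v \in H_0(M')$ is $|J|$ if $u$ and $v$ agree in $H_0(M \cup_N M')$, and is zero otherwise. So $T$ respects composition, and is a TQFT. The entries of $T(M)$ are multiples of the order of $\ker(H^1(M) \to H^1(\partial M))$. Hence $T(M)=0$ whenever the interior of $M$ contains a closed connected two-sided hypersurface which does not separate its component.

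Next we use a connected version of the universal construction of \cite{BHMV}. For connected $N$, let $V(N)$ be the vector space spanned by the connected manifolds with boundary $N$, modulo the kernel of the pairing given by $f$. It is finite-dimensional, with dual $V(\ol{N})$. A connected manifold with boundary components $N_1, \ldots, N_j$ determines an element of $\bigotimes_i V(N_i)$, namely the multilinear form on the $V(\ol{N_i})$ given by capping off each $N_i$ and applying $f$. This is well defined because capping off all but one component leaves a connected manifold. If two different connected manifolds are glued along one boundary component then their tensors are contracted: once all other components are capped off, this is the definition of the pairing.

Extend $V$ to all objects and bordisms by taking tensor products over components. It respects identities, disjoint unions and the symmetry, but need not respect composition. We claim that $F := V \otimes T$ does. Given $M \cup_N M'$, form the graph with a vertex for each component of $M \sqcup M'$ and an edge for each component of $N$. If it is a forest, gluing one edge at a time shows that $V(M \cup_N M') = V(M') V(M)$. If not, some component of $N$ is non-separating, so $T(M') T(M) = T(M \cup_N M') = 0$, and both $F(M')F(M)$ and $F(M \cup_N M')$ vanish.
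\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields} in characteristic $p$]
Fix a character $\chi$ of $\Theta_d/R_d$, and let $\beta = z/|z|$, with $\beta=0$ where $z=0$. This invariant takes finitely many values and its gluing matrices have finite rank. Indeed $\beta=z$ in Case I, and in Case II this is part of Theorem \ref{thm:Kervaire}. A row of a matrix of finite rank is determined by its entries in a fixed finite set of columns. So each gluing matrix of $\beta$ has only finitely many different rows.

For a closed oriented $M$ consider the set $S_\chi(M) := \{\beta(M,s) : s \in \Str(M)\}$. Given $N$, choose a point $t$ in each component of $\Str(N)$. For $M$ bounding $N$, the function $M' \mapsto S_\chi(M \cup_N \ol{M'})$ is determined by recording, for each $t$, which rows of the gluing matrix of $\beta$ at $(N,t)$ arise from structures $s \in \Str(M,t)$. So the gluing matrices of $S_\chi$ also have finitely many different rows.

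It follows that Lemma \ref{lem:charp} applies to any $\Bbbk$-valued function $f$ of the tuple $(S_\chi(M))_\chi$. By \eqref{eq:zsphere} we have $S_\chi(\Sigma) = \{\chi(\Sigma)\}$, so this tuple determines the class of $\Sigma$ in $\Theta_d/R_d$. As $H^1(\Sigma;\bF_p)=0$, this proves the second assertion, and with it the first.
\end{proof}

\subsection*{Characteristic zero}

Here the task is to define the theories over a number field. Let $L$ be a cyclotomic field containing the values of $z$ and $\chi$, and let $\cat{C} = \cat{C}(z,L)$, a category built from $B$-manifolds.

\begin{lemma}\label{lem:fg}
The category $\cat{C}$ is generated by finitely many objects under tensor products, duals, direct sums and summands.
\end{lemma}

\begin{proof}
The classes of those $B$-manifolds which are non-zero in $\cat{C}$ form a subgroup of the finitely-generated group $\Omega^B_{d-1}$. Choose finitely many such manifolds generating it. Any non-zero $N$ is bordant to a tensor product $P$ of these and their duals, and is a summand of $(N \otimes P^\vee) \otimes P$. So it suffices to generate the nullbordant manifolds $N$.

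In Case I, let $U : \emptyset \leadsto N$ be a nullbordism. Both $U^\dagger U$ and $U U^\dagger$ are bordant to identity morphisms relative to the boundary. As $z$ is a bordism invariant, $U$ is an isomorphism in $\cat{C}$.

In Case II write $d = 2n-1$ and $m = n-1$; here $m \geq 4$, since $\bP_6=0$. Suppose that $U : N \leadsto N'$ has a single handle, of index $i \neq n$. Then $U \times I$ is a bordism from $N \times I$ to $U^\dagger U$ with a single handle of index $i$. By Theorem \ref{thm:Kervaire} (c), applied to this surgery or to its reverse, $U^\dagger U$ is a non-zero multiple of the identity in $\cat{C}$. Thus $N$ is a summand of $N'$. Taking $i = d-1$ shows that a connected-sum $N_1 \# N_2$ is a summand of $N_1 \otimes N_2$.

By surgery below the middle dimension \cite[Proposition 4]{Kre}, which uses handles of index at most $m$, we may therefore suppose that $N \to B$ is $m$-connected. Fix one nullbordant manifold $P$ with this property. Choose a bordism $Y : P \leadsto N$, and use surgery to make $Y \to B$ $m$-connected too. These manifolds are simply connected, and $(Y,P)$ and $(Y,N)$ are $(m-1)$-connected, so $Y$ has a decomposition with handles of index $m$ and $m+1$ only \cite{Sma}. Its middle level $N'$ is obtained from each of $P$ and $N$ by attaching $m$-handles. In particular $N$ is a summand of $N'$.

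The attaching spheres in $P$ are nullhomotopic, as $\pi_{m-1}(P) \cong \pi_{m-1}(Y)$. Since $\pi_m(P) \to \pi_m(B)$ is onto, we can choose each nullhomotopy so that its union with the core of the handle is trivial in $\pi_m(B)$. Represent the nullhomotopies by disjoint embedded discs, by pushing double points off across their boundaries. The resulting $m$-spheres in $Y$ have stably trivial normal bundles of rank $m+1$, which are therefore trivial. So $N'$ is the connected-sum of $P$ with copies of $S^m \times S^m$, each carrying some $B$-structure. There are finitely many such structures up to homotopy, and together with $P$ they generate $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields} in characteristic zero]
We first carry out the finite path integral of \cite[Sections 2.2 and 4]{RSP} with values in $\cat{C}$. For an oriented $N$, the objects $(N,t)$ form a local system on $\Str(N)$. Let $G(N)$ be its colimit, with structure maps $\iota_t : (N,t) \to G(N)$. This is a finite sum of coinvariants of finite groups, so it exists in $\cat{C}$. For $M : P \leadsto Q$ define $G(M)$ by
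$$G(M) \circ \iota_t = \int_{s \in \Str(M), \ s|_P = t} \iota_{s|_Q} \circ (M,s).$$
By Fubini's theorem $G : \cat{Bord}_d^{SO} \to \cat{C}$ is a symmetric monoidal functor, and $G(M) = Z(M)$ for closed $M$.

Given $v = \sum c_i M_i : \emptyset \to N$, put $v_t = \sum c_i \int_{s \in \Str(M_i,t)} (M_i,s)$. Then $G(v) = \int_t \iota_t v_t$, while \eqref{eq:Fubini} says that $Z(v^\dagger v) = \int_t z(v_t^\dagger v_t)$. So if $v$ is null for $Z$ then every $v_t$ is null for $z$, and $G(v)=0$. By duality $G$ kills all null morphisms, so it factors through $\cat{C}(Z,L)$.

Call an object \emph{even} if one of its exterior powers vanishes. By Lemma \ref{lem:DR} all objects of $\cat{C}(Z,L)$ are even, so $G$ lands in the subcategory $\cat{C}^+ \subseteq \cat{C}$ of even objects. By the same lemma each object $X$ of $\cat{C}$ splits over $\bC$ into even and odd parts $X^\pm$. The splitting is canonical, hence invariant under $\operatorname{Aut}(\bC/L)$, hence defined over $L$. Lemma \ref{lem:fg} gives a self-dual generator $X$ of $\cat{C}$, and then $X^+ \oplus (X^- \otimes X^-)$ generates $\cat{C}^+$.

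Deligne proved that a tensor category in characteristic zero whose objects are all even is Tannakian, and that a Tannakian category with a generator has a fibre functor over a finite extension \cite[Th\'eor\`eme 7.1 and Corollaire 6.20]{Del}. Composing such a functor with $G$ gives a TQFT $F'$ over a number field $L'$, which we may take to be Galois over $\bQ$. It kills \eqref{eq:null}, and $F'(D^d) \neq 0$ because $F'(S^d) = Z(S^d) \neq 0$.

If $\Sigma \notin R_d$, choose $\chi$ with $\chi(\Sigma) \neq 1$, so that $F'(D^d \# \Sigma) \neq F'(D^d)$. The same inequality holds in the direct sum of the Galois conjugates of $F'$. The Galois group acts semilinearly on this sum by monoidal natural automorphisms, so the sum descends to $\bQ$. Extending scalars to $\Bbbk$ finishes the proof.
\end{proof}

\section*{Other tangential structures}

Let $\theta$ be a tangential structure, given by a nonempty space over $B\mathrm{O}(d)$. By \cite[Theorem 3]{GRW}, equation \eqref{eq:GRW} remains true for TQFTs on $\cat{Bord}_d^\theta$, provided $M \# \Sigma$ is given a suitable $\theta$-structure. For every other homotopy sphere it fails, whichever structure is chosen.

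\begin{theorem}\label{thm:theta}
There is a TQFT $F^\theta : \cat{Bord}^\theta_d \to \cat{Vect}_\bC$ such that for every $\Sigma \in \Theta_d \setminus R_d$
$$F^\theta(D^d \# \Sigma, \ell) \neq F^\theta(D^d, \ell')$$
for all $\theta$-structures $\ell$ and $\ell'$ agreeing on the boundary. Likewise $F^\theta(\Sigma,\ell) \neq F^\theta(S^d,\ell')$ for any $\theta$-structures on $\Sigma$ and $S^d$.
\end{theorem}

\begin{proof}
Let $F$ be the theory constructed in the proof of Theorem \ref{thm:main}. Summing over orientations $o$ gives an unoriented TQFT, with $F^{\mathrm{O}}(N) = \bigoplus_o F(N,o)$ and $F^{\mathrm{O}}(M) = \sum_o F(M,o)$. For $\Sigma \notin R_d$ we have
$$F^{\mathrm{O}}(\Sigma) = 2\sum_\chi m_\chi F_\chi(S^d) \operatorname{Re} \chi(\Sigma) < F^{\mathrm{O}}(S^d).$$
Capping off with a disc shows that $F^{\mathrm{O}}(D^d \# \Sigma) \neq F^{\mathrm{O}}(D^d)$ as well. Define $F^\theta$ by forgetting the $\theta$-structure and applying $F^{\mathrm{O}}$.
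\end{proof}

\appendix
\section*{Appendix: Gauss sums and the Kervaire sphere}

Here $d = 2n-1$ with $n$ odd, and we suppose that the Kervaire sphere $\Sigma_K \in \bP_{2n}$ is exotic, so that $n \neq 1,3,7$. Homology and cohomology have coefficients in $\bF_2$, and
$$\kappa(M) := \sum_{j<n} (-1)^j \dim H^j(M).$$

\begin{theorem}\label{thm:Kervaire}
Let $\chi$ be a character of $\Theta_d$ with $\chi(\Sigma_K)=-1$. For some $B=B_r$ there is an invariant $\beta$ of closed $d$-dimensional $B$-manifolds, whose non-zero values lie in a finite group of roots of unity, such that $\beta$ and $z := 2^{\kappa/2} \beta$ have the following properties.
\begin{enumerate}[(a)]
\item $\beta(\Sigma,s) = \chi(\Sigma)$ for every $\Sigma \in \Theta_d$ and every $s \in \Str(\Sigma)$.
\item $z$ is positive, and the gluing matrices of $\beta$ have finite rank.
\item If there is a $B$-bordism from $M$ to $M'$ with a single handle, of index $i<n$, then $z(M') = 2^{(-1)^i/2} z(M)$.
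\end{enumerate}
\end{theorem}

Brown \cite{Brown} expressed the Kervaire invariant as a Gauss sum, which can be read as an invertible $2n$-dimensional gauge theory \cite{BLT}. We impose the Dirichlet boundary condition on this theory, and choose $B$ so that the result depends only on the boundary. The model for this is the relation between the Crane--Yetter and Reshetikhin--Turaev invariants. Related ideas on boundary conditions for invertible framed theories have been announced by Johnson-Freyd and Reutter \cite{JF}; we do not use them.

\subsection*{Gauss sums}

Let $K = K(\bZ/2,n)$, and fix an even multiple $r$ of $r_0$. A $2n$-dimensional $B_r$-manifold $X$ and a class $x \in H^n(X,\partial X)$ determine a relative bordism class $[X,x] \in \Omega^{B_r}_{2n}(K,*)$. By Lemma \ref{lem:B} (b) the Wu class $v_{n+1}$ vanishes on $B_r$. Under this hypothesis Brown \cite[Section 1]{Brown} constructs a homomorphism $h$ from $\Omega^{B_r}_{2n}(K,*)$ to the fourth roots of unity, injective on $\pi_{2n}^s(K) = \bZ/2$, such that $q_X(x) := h([X,x])$ satisfies
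\begin{equation}\label{eq:quadratic}
q_X(x+y) = q_X(x) \, q_X(y) \, (-1)^{\langle xy, [X] \rangle}.
\end{equation}
By its definition $q$ is unchanged when a class is extended by zero from a codimension-zero submanifold, and it is conjugated on passing to the mirror image. In particular \eqref{eq:quadratic} for manifolds with boundary follows from the closed case by doubling. If $X$ is stably framed and $(n-1)$-connected, with boundary a homotopy sphere, then $q_X$ is the Kervaire--Milnor form written multiplicatively \cite{Browder, Brown}.

Put $\Gamma(X) := \sum_x q_X(x)$. Let $\gamma(X) := \Gamma(X)/|\Gamma(X)|$, or $0$ if $\Gamma(X)=0$. Call a closed $d$-dimensional $B_r$-manifold $M$ \emph{admissible} if $q_{M \times I} \equiv 1$ on $H^n(M \times I, \partial) \cong H^{n-1}(M)$. Homotopy spheres are admissible, and a manifold is admissible exactly when all its components are.

The radical $\mathrm{Rad}$ of the pairing on $H^n(X,\partial X)$ is the image of $H^{n-1}(\partial X)$, that is, it consists of the classes supported in a collar. The function $q_X$ restricts to a character of it, and \eqref{eq:quadratic} gives
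\begin{equation}\label{eq:modulus}
|\Gamma(X)|^2 = \sum_{x,u} q_X(x+u)\ol{q_X(x)} = |H^n(X,\partial X)| \sum_{u \in \mathrm{Rad}} q_X(u).
\end{equation}
So $\gamma(X) \neq 0$ if and only if $\partial X$ is admissible.

\begin{lemma}\label{lem:indep}
There is a multiple $r'$ of $r$ such that, for $B_{r'}$-manifolds $X$, the number $\gamma(X)$ depends only on the $B_{r'}$-manifold $\partial X$.
\end{lemma}

\begin{proof}
Let $W$ be a closed $2n$-dimensional $B_r$-manifold, and suppose that $q_W \equiv 1$ on a subspace $J \subseteq H^n(W)$. By \eqref{eq:quadratic} the sum of $q_W$ over a coset of $J$ vanishes unless the coset lies in $J^\perp$. Thus
\begin{equation}\label{eq:reduction}
\Gamma(W) = \sum_{x \in J^\perp} q_W(x).
\end{equation}
If $W = \partial Y$ we may take $J = J^\perp$ to be the image of $H^n(Y)$, and so $\gamma(W)=1$. Hence $\gamma$ is a character of $\Omega_{2n}^{B_r}$. Its values are eighth roots of unity \cite{Brown}. As $\Sigma_K$ is exotic, every closed stably framed $2n$-manifold is framed bordant to a homotopy sphere \cite[Section 8]{KM}, so $\gamma$ is trivial on the image of $\pi_{2n}^s$. By Lemma \ref{lem:B} (d) with $m=8$, there is an $r'$ such that $\gamma(W)=1$ for all closed $B_{r'}$-manifolds $W$.

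Now let $X$ and $X'$ be $B_{r'}$-manifolds with boundary $M$. If $M$ is not admissible then $\gamma(X) = 0 = \gamma(X')$. Otherwise apply \eqref{eq:reduction} to $W = X \cup_M \ol{X'}$, with $J$ the space of classes supported in a bicollar of $M$. By Poincar\'e duality in $M$, the space $J^\perp$ is the kernel of restriction to $M$, which is the image of $H^n(X,M) \oplus H^n(X',M)$. So $\Gamma(W)$ is a positive multiple of $\Gamma(X)\ol{\Gamma(X')}$. As $\gamma(W)=1$, we get $\gamma(X) = \gamma(X')$.
\end{proof}

\subsection*{The boundary invariant}

From now on $B = B_{r'}$. The isomorphism classes of admissible $B$-manifolds form a free commutative monoid under disjoint union. By Lemma \ref{lem:indep} the rule
\begin{equation}\label{eq:beta}
\beta(\partial X) = \gamma(X)
\end{equation}
defines a homomorphism on the submonoid of nullbordant ones. Its values are eighth roots of unity, being the phases of the Gauss sums of the nondegenerate forms on $H^n(X,\partial X)/\mathrm{Rad}$. Pass to group completions and use the divisibility of $U(1)$ to extend $\beta$ to a homomorphism on the whole monoid. It has finite image, since $\Omega_d^B$ is finite. Set $\beta=0$ on inadmissible manifolds. Then $\beta$ is multiplicative and \eqref{eq:beta} holds for all $X$. Taking $X = M \times I$ shows that $\beta(\ol{M}) = \ol{\beta(M)}$. All of this remains true if we multiply $\beta$ by a character of $\Omega_d^B$.

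\begin{proof}[Proof of Theorem \ref{thm:Kervaire} (a)]
Let $\Theta_d^{\mathrm{sfr}}$ be the group of stably framed homotopy spheres. The standard bordism $X$ from $\Sigma \sqcup \Sigma'$ to $\Sigma \# \Sigma'$ has $H^n(X,\partial X)=0$, so $\beta$ restricts to a character of $\Theta_d^{\mathrm{sfr}}$.

Suppose that an element $\Sigma$ of this group vanishes in $\Omega_d^B$. By Lemma \ref{lem:B} (c) it is the boundary of a stably framed manifold $X$, which we may take to be $(n-1)$-connected. Then $\gamma(X)$ is $1$ or $-1$ according as the Arf invariant of $q_X$ is $0$ or $1$, that is, according as $\Sigma$ is $S^d$ or $\Sigma_K$ \cite[Section 8]{KM}. So $\beta(\Sigma) = \chi(\Sigma)$.

Therefore $\chi \beta^{-1}$ descends to the image of $\Theta_d^{\mathrm{sfr}}$ in $\Omega_d^B$. Extend it to a character of $\Omega^B_d$ and multiply $\beta$ by this character. Now $\beta = \chi$ on $\Theta_d^{\mathrm{sfr}}$, and by Lemma \ref{lem:B} (a) every $B$-structure on a homotopy sphere comes from a stable framing.
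\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kervaire} (c)]
Let $X$ be the bordism. It is obtained from $M$ by attaching a cell of dimension $i<n$, and from $M'$ by attaching a cell of dimension $2n-i>n$. So $\kappa(M') = \kappa(X) = \kappa(M) + (-1)^i$, and both $H_n(M)$ and $H_n(M')$ surject onto $H_n(X) \cong H^n(X,\partial X)$. Thus every class in $H^n(X,\partial X)$ is supported in a collar of $M$, and also in a collar of $M'$. It follows that the admissibility of $M$, and that of $M'$, are each equivalent to $q_X \equiv 1$. When this holds $\gamma(X)=1$. In either case $\beta(M') = \beta(M)$.
\end{proof}

\subsection*{Positivity}

The factor $2^{\kappa/2}$ is chosen so that $z$ is a finite path integral. Write $e$ for the Euler characteristic.

\begin{lemma}\label{lem:integral}
For every $2n$-dimensional $B$-manifold $X$,
$$z(\partial X) = 2^{e(X)/2} \int_{\map((X,\partial X),(K,*))} q_X.$$
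\end{lemma}

\begin{proof}
Put $a_j = \dim H^j(X,\partial X)$ and $b_j = \dim H^j(X)$. The $i$th homotopy group of the mapping space is $H^{n-i}(X,\partial X)$, so the integral is a positive multiple of $\Gamma(X)$. It therefore suffices to compare absolute values when $\partial X$ is admissible. By \eqref{eq:modulus}, and since $n$ is odd, the absolute value of the integral is $2^c$ with
$$c = \tfrac{1}{2}(a_n + \dim \mathrm{Rad}) - \sum_{j<n} (-1)^j a_j.$$
The long exact sequence of the pair and Lefschetz duality give, respectively,
$$\dim \mathrm{Rad} = \kappa(\partial X) + \sum_{j<n} (-1)^j (a_j - b_j), \qquad e(X) = -a_n + \sum_{j<n} (-1)^j (a_j + b_j).$$
So $c = \tfrac{1}{2}(\kappa(\partial X) - e(X))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kervaire} (b)]
Fix a closed $(d-1)$-dimensional $B$-manifold $N$. The classes of admissible manifolds form a subgroup of the finite group $\Omega_d^B$. Call two nullbordisms $M$ and $M'$ of $N$ equivalent if $[M \cup_N \ol{M'}]$ lies in this subgroup. By \eqref{eq:cocycle} this is an equivalence relation with finitely many classes. The gluing matrix of $z$ vanishes between different classes, so we may restrict to one class $\{M_i\}$. Fix a member $M_0$ of it.

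For each $i$ choose an admissible $P_i$ and a $B$-manifold $X_i$ with boundary $(M_i \cup_N \ol{M_0}) \sqcup P_i$, having a corner along $N$. Then $X_{ij} := X_i \cup_{M_0} \ol{X_j}$ has boundary $(M_i \cup_N \ol{M_j}) \sqcup P_i \sqcup \ol{P_j}$. Lemma \ref{lem:integral} gives
$$z(M_i \cup_N \ol{M_j}) \cdot z(P_i) \, \ol{z(P_j)} = 2^{(e(X_i) + e(X_j) - e(M_0))/2} \cdot I_{ij},$$
where $I_{ij}$ is the integral of $q_{X_{ij}}$ over $\map((X_{ij},\partial X_{ij}),(K,*))$. As $z(P_i) \neq 0$, it is enough to show that $(I_{ij})$ is Hermitian, positive semidefinite and of finite rank.

Let $\mathcal{Y} = \map((M_0,N),(K,*))$. For $y \in \mathcal{Y}$ let $\mathcal{X}_i(y)$ be the space of maps $X_i \to K$ which extend $y$ and send $M_i \sqcup P_i$ to the basepoint. By Fubini's theorem,
$$I_{ij} = \int_{y \in \mathcal{Y}} \int_{x \in \mathcal{X}_i(y)} \int_{x' \in \mathcal{X}_j(y)} h([X_{ij}, x \cup x']).$$
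Fix $y$. Unless all the $\mathcal{X}_i(y)$ are empty, choose an index $l$ and a map $x'' \in \mathcal{X}_l(y)$. The bordism giving \eqref{eq:cocycle}, now formed along $M_0$ and equipped with its map to $K$, shows that
$$[X_{ij}, x \cup x'] = [X_{il}, x \cup x''] - [X_{jl}, x' \cup x''] \in \Omega^B_{2n}(K,*).$$
Put $v_i(y) = \int_{x \in \mathcal{X}_i(y)} h([X_{il}, x \cup x''])$, or $v_i(y)=0$ if there is no such $l$. Doing this for one $y$ in each component of $\mathcal{Y}$, we obtain
$$I_{ij} = \int_{y \in \mathcal{Y}} v_i(y) \, \ol{v_j(y)}.$$
This is a Gram matrix of vectors in a Hilbert space of dimension $|H^n(M_0,N)|$. So $z$ is positive.

Finally, by the Mayer--Vietoris sequence $\kappa(M \cup_N \ol{M'}) - \kappa(M) - \kappa(M')$ depends only on $N$ and on the images of $H^{n-1}(M)$ and $H^{n-1}(M')$ in the finite group $H^{n-1}(N)$. So the gluing matrices of $2^{-\kappa/2}$ have finite rank. An entrywise product of two matrices of finite rank has finite rank, so the same holds for $\beta = 2^{-\kappa/2} z$.
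\end{proof}

\end{document}
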